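\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\irr}{\mathbf 1_{\rm irr}}
\newcommand{\KAT}{K_{\rm AT}}
\newcommand{\Tmix}{T_{\rm mix}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\arctanh}{\operatorname{arctanh}}
\title{Influence bounds and optimal mixing\\for critical and near-critical Ising models}
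\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
For an Ising model on an $n$-vertex graph of maximum degree $\Delta\ge3$,
we prove that single-site Glauber dynamics mixes in $O(n^{3/2})$ steps at
the tree uniqueness threshold. This matches the known lower bound, and
replaces the previous exponent $2+2/(\Delta-2)$.
The couplings may have arbitrary signs, the external fields are arbitrary,
and the constant is absolute.
At relative distance $\delta$ below the threshold, entropy tensorizes with
a constant of the optimal order $1/\delta$.
At a small relative distance $\varepsilon$ above it, the mixing time is at most
$Cn^{3/2}e^{Cn\varepsilon^2}$.
We also extend the influence bound $C(\sqrt n+n\varepsilon)$ from
ferromagnets to all signs.
The main step is a localization by sparse binary observations,
every outcome of which lowers the susceptibility at the sharp rate.
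\end{abstract}

\section{Introduction and statements}

At the tree uniqueness threshold, Glauber dynamics for the Ising model
mixes in polynomial time, but not always in nearly linear time.
Chen, Chen, Yin and Zhang~\cite{CCYZ} placed the worst-case mixing time between
$\Omega_\Delta(n^{3/2})$ and $\widetilde O(n^{3+4/(\Delta-2)})$, and conjectured
that the influence matrix has largest eigenvalue $O(\sqrt n)$.
For ferromagnets a polynomial bound also appears in~\cite{BBD},
which builds on~\cite{BD}.
Bencs et al.~\cite{NBW} bounded the total influence on regular graphs by
$O_\Delta(\sqrt n\log n)$. Pei~\cite{Pei} proved a square-root
bound for ferromagnets, with an extension above the threshold.
Both papers deduce mixing in $\widetilde O(n^{2+2/(\Delta-2)})$ steps,
the best bound that we know of.
The square-root order cannot be lowered, so the remaining loss occurs in
the passage from influence to mixing. We remove that loss, along with the
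restriction to ferromagnets in~\cite{Pei}.

Throughout, $G=(V,E)$ is a simple graph on $n\ge1$ vertices whose degrees are
at most $\Delta$, where $\Delta\ge3$. The couplings are real numbers with
$|J_e|\le\beta$. For $a\in\R^V$ let
\[
 \mu_a(\sigma)\propto
 \exp\Big\{\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}a_v\sigma_v\Big\},
 \qquad\sigma\in\{-1,1\}^V,
\]
and let
$\Psi_a(u,v)=\mu_a(\sigma_v=1\mid\sigma_u=1)-\mu_a(\sigma_v=1\mid\sigma_u=-1)$.
The norm $\|\Psi_a\|_\infty$ is the largest absolute row sum. Put
\[
 d=\Delta-1,\qquad\theta=1/d,\qquad\beta_c=\arctanh\theta,\qquad
 \varepsilon=(d\tanh\beta-1)_+,\qquad\delta=(1-d\tanh\beta)_+ .
\]
We call $\delta$ the slack. The letters $C$ and $c$ denote positive absolute
constants, which may change between occurrences. In particular they do not
depend on $\Delta$ or on the fields.

\begin{theorem}\label{thm:influence}
For all fields, every pinning, every free vertex $u$ and every set $U$ of
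$k\ge1$ free vertices, the influence matrix of the conditional measure satisfies
\[
 \sum_{v\in U}|\Psi(u,v)|\le C(\sqrt k+k\varepsilon).
\]
\end{theorem}

When $J_e\ge0$ and $U$ contains all free vertices, this is the main result
of~\cite{Pei}, where the constants are explicit.
At $\varepsilon=0$ it gives the bound conjectured in~\cite{CCYZ}.
For fixed degree that case would also follow, by the reduction
in~\cite{NBW}, from a square-root bound on the expected self-intersection time of
the non-backtracking walk. That birthday problem is the subject of
Dozier's paper~\cite{Dozier}, and we claim no priority for this case.

Our main results are the next two. Write $D$ for relative entropy and
\[
 \cE(\pi\|\mu)=\sum_{v\in V}\E_\pi\,
 D\big(\pi(\sigma_v\in\cdot\mid\sigma_{V\setminus v})\,\big\|\,
       \mu(\sigma_v\in\cdot\mid\sigma_{V\setminus v})\big).
\]
The approximate tensorization constant $\KAT$ is the least $K$ such that
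$D(\pi\|\mu_a)\le K\cE(\pi\|\mu_a)$ for all probability measures $\pi$.
The Glauber chain resamples one uniformly chosen spin from its conditional law
at each step. Its mixing time $\Tmix$ is measured from the worst initial
state, to total variation distance $1/4$.

\begin{theorem}\label{thm:AT}
For all fields, $\KAT\le C/\delta$ if $\delta>0$, and
$\KAT\le C\sqrt n\,e^{Cn\varepsilon^2}$ if $\varepsilon\le1/64$.
\end{theorem}

\begin{theorem}\label{thm:mixing}
For all fields,
\[
 \Tmix\le Cn^{3/2}e^{Cn\varepsilon^2}\quad\text{if }\varepsilon\le1/64,
 \qquad
 \Tmix\le \frac{Cn}{\delta}\log(2n\delta^2)\quad\text{if }\delta\ge n^{-1/2}.
\]
In particular, $\Tmix\le Cn^{3/2}$ whenever all $|J_e|\le\beta_c$.
\end{theorem}

With the lower bound in \cite[Theorem~1.2]{CCYZ}, this shows that the
worst-case critical mixing time has order exactly $n^{3/2}$ for every fixed
$\Delta\ge3$. Prodromidis and Sly~\cite{PS} prove a lower bound of the same
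order on random regular graphs.
The order $1/\delta$ in Theorem~\ref{thm:AT} is also optimal; see the end of
Section~\ref{sec:AT}.
The scales in Theorem~\ref{thm:mixing} are those of the
Curie--Weiss model~\cite{DLP}, although we do not prove a lower bound
matching the factor $e^{Cn\varepsilon^2}$.
Ju, Liu and Yin~\cite{JLY} treat the corresponding window for the hard-core
model, with critical upper bound
$\widetilde O(n(n/\Delta)^{1+1/(\Delta-2)})$.
For zero-field ferromagnets, Miao~\cite{Miao} samples at the threshold in
nearly linear time by an algorithm other than Glauber dynamics.

Theorem~\ref{thm:influence} follows the strategy of~\cite{Pei}, also used
in~\cite{JLY}, of deriving a susceptibility bound from the response to a
finite field. A Gaussian observation takes the place of the ferromagnetic
correlation inequalities.
For Theorem~\ref{thm:AT} we use localization in the sense of Chen and
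Eldan~\cite{CE}, viewed as noisy observation of the spins~\cite{EM,CCYZ}.
If the susceptibility after an observation of strength $t$ is at most $A/t$,
the method loses a factor $\delta^{-A}$, so we need $A=1$.
The earlier Ising bounds maximize over the fields that the observation
creates, and get $A=2\Delta/(\Delta-2)$.
We use the fact that these fields damp correlations, an effect exploited for
strong random fields in~\cite{EEGP}.
We observe only sparse sets of vertices, chosen by the local lemma, and show
that \emph{every} outcome has susceptibility at most $(1+o(1))/t$,
with an error that is summable over scales.

\section{Cavity response}\label{sec:cavity}

Write $m_u(y)$ for the mean of $\sigma_u$ under $\mu_y$, and $m(\pi)$ for the
mean vector of a measure $\pi$. Put $f_J(x)=\arctanh(\tanh J\tanh x)$.
We use Weitz's tree~\cite{Weitz}. Its nodes $\nu$ are the self-avoiding paths
from a vertex $u$, its root $o$ is the trivial path, and the children of a
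node are its one-step extensions. Let $v(\nu)$ be the endpoint of $\nu$.
For $\nu\ne o$, let $J_\nu$ be the coupling on its last edge.
A sum over $c$ runs over the children of the node in question.

\begin{lemma}\label{lem:tree}
For an Ising model on any finite graph there are numbers $\zeta_\nu$,
independent of $y$, such that the solution of
\begin{equation}\label{eq:tree}
 x_\nu=y_{v(\nu)}+\zeta_\nu+\sum_cf_{J_c}(x_c)
\end{equation}
has $x_o=\arctanh m_u(y)$. Here $\zeta_\nu$ is a sum of terms
$\pm J_{v(\nu)w}$, one for each neighbor $w$ of $v(\nu)$ that lies on $\nu$
and is not its penultimate vertex.
\end{lemma}
\begin{proof}
Let $w_1,w_2,\dots$ be the neighbors of $u$. Setting $\sigma_u=\pm1$ adds the
field $\pm J_{uw_i}$ at each $w_i$ in $G-u$.
Switch these signs from minus to plus one at a time.
The $i$th switch multiplies the partition function by
$\exp\{2f_{J_{uw_i}}(x_i)\}$, where $\tanh x_i$ is the magnetization of $w_i$
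in $G-u$ with added fields $J_{uw_j}$ at $w_j$ for $j<i$ and $-J_{uw_j}$ at $w_j$ for
$j>i$. Hence $\arctanh m_u=y_u+\sum_if_{J_{uw_i}}(x_i)$.
Now use induction on the number of vertices.
\end{proof}

If $\tanh|J|\le q<1$, then
\begin{equation}\label{eq:slope}
 |f_J'(x)|\le\frac{q(1-\tanh^2x)}{1-q^2\tanh^2x}
          \le q\big(1-(1-q^2)\tanh^2x\big).
\end{equation}
The derivative of $\arctanh m_u(y)$ in $y_v$ is $\Psi_y(u,v)$, so we may
bound influences by differentiating \eqref{eq:tree}, as in~\cite{CLV}.
Put $p_\nu=f_{J_\nu}'(x_\nu)$, $\omega_o=1$, and
$\omega_c=\omega_\nu|p_c|$ for a child $c$ of $\nu$.
We regard a function of vertices as a function of directed edges through the
head, and a function of directed edges as a function of non-root nodes through
the last edge. With
\[
 \av F=\sum_{\nu\ne o}\omega_\nu F(\nu),\qquad\chi=\chi_u(y)=\av1,
\]
every $F:V\to[0,\infty)$ satisfies
\begin{equation}\label{eq:paths}
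 \sum_v|\Psi_y(u,v)|F(v)\le F(u)+\av F.
\end{equation}
Since $|p_\nu|\le\tanh\beta$, a geometric series gives
\begin{equation}\label{eq:subcritical}
 \chi\le\frac3{2\delta},\qquad\|\Psi_y\|_\infty\le\frac3\delta
 \qquad\text{if }\delta>0.
\end{equation}

Write $e\to e'$ if $e=(v,w)$ and $e'=(w,z)$ are directed edges with $z\ne v$.
The non-backtracking kernel $B(e,e')=\theta\one\{e\to e'\}$ has row and
column sums at most one.

\begin{proposition}\label{prop:response}
Let $y,b\in\R^V$ and $\lambda>0$.
\begin{enumerate}
\item Add to the model couplings $J'_{vw}$ between arbitrary pairs of vertices,
with $\sum_w|J'_{vw}|\le\kappa$ for all $v$. If $\lambda\ge\varepsilon+8\kappa$,
the new model satisfies
$|m_u(y+b)-m_u(y)|\le C(\|b\|_\infty/\lambda+\sqrt\lambda)$ for all $u$.
\item If $\lambda\ge\varepsilon$, the original model satisfies
$\|m(y+b)-m(y)\|_2\le C(\|b\|_2/\lambda+\sqrt{n\lambda})$.
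\end{enumerate}
\end{proposition}
\begin{proof}
Both bounds are trivial for $\lambda>1/60$, so assume $\lambda\le1/60$.
Then $\Delta\tanh\beta\le2$.
Put $\psi(X)=2f_\beta(X/2)$, so that $\psi(X)\le X\tanh\beta$.
Since $f_\beta'$ is even and nonincreasing on $[0,\infty)$, we have
$|f_J(x)-f_J(x')|\le\psi(|x-x'|)$ for $|J|\le\beta$.
By \eqref{eq:slope}, $df_\beta'(x)\le(1+\lambda)(1-\frac12\tanh^2x)$, and this is at
most $1-\lambda$ for $x\ge3\sqrt\lambda$. Integrating,
\begin{equation}\label{eq:contraction}
 d\psi(X)\le(1-\lambda)X+12\lambda^{3/2}\qquad(X\ge0).
\end{equation}
Call $|x_\nu(y+b)-x_\nu(y)|$ the discrepancy at $\nu$.

For the first assertion, use the tree of the complete graph on $V$.
Let $X'$ be the largest discrepancy, and $X$ the largest among nodes whose
last edge lies in $G$ (zero if there are none).
As $\partial_Jf_J(x)\le x$ for $x\ge0$, a child reached along $vw$
contributes at most $\psi(X)\one\{vw\in E\}+|J'_{vw}|X'$ to the discrepancy of its
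parent. With $h=\|b\|_\infty$ this gives
\[
 X\le h+d\psi(X)+\kappa X',\qquad X'\le h+2X+\kappa X'.
\]
Thus $X'\le2h+4X$. By \eqref{eq:contraction} and $4\kappa\le\lambda/2$, we get
$\lambda X/2\le2h+12\lambda^{3/2}$, which bounds $X'$ as required.

For the second, let $X_e$ be the largest discrepancy, over all roots, at a
node with last edge $e$. Then
$X\le|b|+(1-\lambda)BX+12\lambda^{3/2}$ pointwise on directed edges.
Since $B$ is a contraction in $\ell^2$,
$\|X\|_2\le\sqrt\Delta\,(\|b\|_2/\lambda+12\sqrt{n\lambda})$.
The discrepancy at the root $u$ is at most
$|b_u|+\tanh\beta\sum_{w\sim u}X_{(u,w)}$. Cauchy--Schwarz finishes the proof.
\end{proof}

We will twice use the entropy inequality
\begin{equation}\label{eq:DV}
 D(\pi\|\mu_y)\ge b\cdot z-\log\E_{\mu_y}e^{b\cdot(\sigma-m(y))},
 \qquad z=m(\pi)-m(y).
\end{equation}
The logarithm equals $\int_0^1b\cdot(m(y+sb)-m(y))\,ds$, which is at most
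$C(\|b\|_2^2/\lambda+n\lambda^2)$ by the second assertion above.
Taking $b=c\lambda z$ yields
\begin{equation}\label{eq:transport}
 \|m(\pi)-m(y)\|_2^2\le\frac C\lambda\big(D(\pi\|\mu_y)+n\lambda^2\big)
 \qquad(\lambda\ge\varepsilon,\ \lambda>0).
\end{equation}

\section{A Gaussian probe}

We prove Theorem~\ref{thm:influence}. Pinning deletes vertices and shifts
fields, so it is enough to treat the unpinned model.
Fix $G$, $J$ and $k$. Let $K\in[1,k]$ be the supremum of
$\sum_{v\in U}|\Psi_a(u,v)|$ over all $a$, all $u$ and all $|U|\le k$.

Fix one choice of $a,u,U$. The row $\Psi_a(u,\cdot)$ does not depend on $a_u$,
so we may arrange that $m_u(a)=0$.
In general $\Cov(\sigma_v,\sigma_w)=\Var(\sigma_v)\Psi_a(v,w)$.
Hence, with $s_v=\pm1$ the sign of $\Psi_a(u,v)$ and $F=\sum_{v\in U}s_v\sigma_v$,
\[
 \Cov(\sigma_u,F)=\sum_{v\in U}|\Psi_a(u,v)|,\qquad\Var F\le kK .
\]
Put $\tau=1/(kK)$ and $Y=\tau F+\sqrt\tau Z$, where $Z$ is an independent
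standard Gaussian. Then $\Var Y\le2\tau$. Given $Y$, the law of $\sigma$ is
proportional to $\mu_a(\sigma)e^{YF-\tau F^2/2}$.
This is an Ising model with added fields $Ys_v$ and added couplings
$-\tau s_vs_w$ on $U$. The absolute row sums of the latter are at most $1/K$.
So Proposition~\ref{prop:response} applies to
$\phi(Y)=\E[\sigma_u\mid Y]$ whenever $\lambda\ge\varepsilon+8/K$, and
\[
 \tau\Cov(\sigma_u,F)=\Cov(\sigma_u,Y)
 =\E\big[(\phi(Y)-\phi(\E Y))(Y-\E Y)\big]
 \le C\big(\tau/\lambda+\sqrt{\lambda\tau}\big).
\]
Divide by $\tau$ and take the supremum. This gives
$K\le C_1/\lambda+C_1\sqrt{\lambda kK}$ with an absolute $C_1\ge4$.
The choice $\lambda=\varepsilon+2C_1/K$ leads to
$K^2\le4C_1^2(kK\varepsilon+2C_1k)$, and therefore to
$K\le C(\sqrt k+k\varepsilon)$.

\section{Binary observations}\label{sec:observations}

Let $\mu=\mu_a$, let $\pi$ be any probability measure, and put
$H=D(\pi\|\mu)$. An \emph{observation} is a random variable $Y$ generated from
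$\sigma$ by a kernel that is the same under $\pi$ and $\mu$.
Write $p,q$ for its laws under $\pi,\mu$, and $\pi^Y,\mu^Y$ for the posteriors.
By the chain rule, the entropy remaining after the observation is
\[
 \cR_Y:=\E_\pi D(\pi^Y\|\mu^Y)=H-D(p\|q).
\]
The chain rule applied conditionally on $\sigma_{V\setminus v}$ gives
$\E_\pi\cE(\pi^Y\|\mu^Y)\le\cE(\pi\|\mu)$. Thus
\begin{equation}\label{eq:compose}
 \cR_Y\le K\cE(\pi\|\mu)\qquad\text{if every $\mu^Y$ has }\KAT\le K .
\end{equation}

A \emph{binary observation of $v$ with amplitude $h\ge0$} takes the values $\pm1$
with probabilities $e^{\pm h\sigma_v}/(2\cosh h)$. Conditioning on it adds
$\pm h$ to the field at $v$ and leaves the couplings unchanged.
Consider finitely many conditionally independent binary observations $Y_i$ of
vertices $v_i$. Suppose that each $h_i^2$ is a continuous, nondecreasing, piecewise
linear function of a parameter $t$. Let $\cR(t)$ be the remaining entropy.
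Away from the breakpoints, put $\Gamma_v=\sum_{i:v_i=v}(h_i^2)'$, and let $h_*$
be the largest amplitude that is currently increasing.

\begin{lemma}\label{lem:rate}
With $z=m(\pi^Y)-m(\mu^Y)$,
\begin{equation}\label{eq:rate}
 -\cR'(t)\le\tfrac12e^{4h_*}\,\E_\pi\sum_v\Gamma_vz_v^2 .
\end{equation}
Suppose also that $\Lambda>0$ satisfies
$\max_u\sum_v|\Psi_{y+b}(u,v)|\Gamma_v\le\Lambda$ whenever $\mu_y$ is a possible
posterior at time $t$ and $|b_v|\le2\Gamma_v/\Lambda$ for all $v$. Then
$-\cR'(t)\le e^{4h_*}\Lambda\cR(t)$.
\end{lemma}
\begin{proof}
Fix $i$ and write $h=h_i$, $\tau=\tanh h$. Let $w^i$ be the outcome $w$ with
its $i$th sign reversed. Then $\tau\partial_\tau p(w)=\frac12(p(w)-p(w^i))$,
and likewise for $q$. With $A=p(w^i)/p(w)$ and $A'=q(w^i)/q(w)$, it follows that
\[
 \tau\partial_\tau D(p\|q)=\frac12\sum_wp(w)\Big(A\log\frac A{A'}-A+A'\Big)
 \le\frac14\sum_wp(w)\frac{(A-A')^2}{\min(A,A')} .
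\]
Now $A$ and $A'$ are the posterior means of
$e^{-2hw_i\sigma_{v_i}}=\cosh2h-w_i\sigma_{v_i}\sinh2h$.
Both are at least $e^{-2h}$, and $|A-A'|=|z_{v_i}|\sinh2h$. Therefore
\[
 \frac{\partial D(p\|q)}{\partial(h^2)}
 \le\frac{e^{2h}\sinh2h}{4h}\,\E_\pi z_{v_i}^2\le\tfrac12e^{4h}\,\E_\pi z_{v_i}^2,
\]
which proves \eqref{eq:rate}.
Next fix an outcome and set $b_v=\Gamma_vz_v/\Lambda$, so that
$|b_v|\le2\Gamma_v/\Lambda$. For $0\le s\le1$, symmetry of the covariance matrix and
$|z_uz_v|\le(z_u^2+z_v^2)/2$ give
$\Var_{\mu_{y+sb}}(b\cdot\sigma)\le\Lambda^{-1}\sum_v\Gamma_vz_v^2$.
The logarithm in \eqref{eq:DV} is at most half of this bound. Hence
$\sum_v\Gamma_vz_v^2\le2\Lambda D(\pi^Y\|\mu^Y)$, and we substitute into \eqref{eq:rate}.
\end{proof}

The next observation weakens every coupling. We bound its cost by the
standard ``less noisy'' comparison of channels; see~\cite{PW,MP}.

\begin{lemma}\label{lem:reduce}
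Let $0<s\le1/100$. There is an observation $Y$ whose posteriors are Ising
models on $G$ with couplings $\sgn(J_e)(|J_e|-s/\Delta)_+$, and which
has the following properties.
\begin{enumerate}
\item If $\|\Psi_y\|_\infty\le\Lambda$ whenever
$\|y-a\|_\infty\le3\sqrt s+2/\Lambda$, then $\cR_Y\ge e^{-36s\Lambda}H$.
\item If $\lambda\ge\varepsilon$ and $\lambda>0$, then
$H-\cR_Y\le Cs\lambda^{-1}(H+n\lambda^2)$.
\end{enumerate}
When $\varepsilon\le1/64$, the new coupling bound $\beta'=(\beta-s/\Delta)_+$ satisfies
$d\tanh\beta'\le(d\tanh\beta-s/3)_+$.
\end{lemma}
\begin{proof}
For $e=uv$ put $\gamma_e=\min(|J_e|,s/\Delta)$ and $\varsigma=\sgn J_e$, with the
convention $\sgn0=1$. Define $h_e$ by $\cosh h_e=e^{2\gamma_e}$.
Make fresh binary observations of $u$ and $v$ with amplitude $h_e$.
According to a hidden fair coin, let $Y_e$ be the first of them, or $\varsigma$
times the second. Twice the probability that $Y_e=w$ is
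\[
 1+w\tanh h_e\,\frac{\sigma_u+\varsigma\sigma_v}2
 =\exp\Big\{wh_e\frac{\sigma_u+\varsigma\sigma_v}2
            -\gamma_e(1+\varsigma\sigma_u\sigma_v)\Big\}.
\]
So $Y=(Y_e)_{e\in E}$ has the stated posteriors. By data processing, revealing all the underlying
binary observations can only increase $D(p\|q)$.

We claim that $D(p\|q)$ increases again if the observations of one vertex are
replaced by a single one of amplitude $3\sqrt s$.
Condition on the observations of all other vertices and use the chain rule.
It then suffices to compare two channels applied to a single spin.
For such a channel, let $Q_m=\frac{1+m}2Q_++\frac{1-m}2Q_-$ be the output law when
the input has mean $m$. Then
\[
 D(Q_{m_1}\|Q_{m_0})=\int_{m_0}^{m_1}(m_1-m)I(m)\,dm,\qquad
 I(m)=\sum_w\frac{(Q_+(w)-Q_-(w))^2}{4Q_m(w)} .
\]
The function $I$ is convex. For the original observations of a vertex $v$,
\[
 I(m)\le I(\pm1)=\frac14\Big(\prod_{e\ni v}(4e^{4\gamma_e}-3)-1\Big)
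 \le\frac{e^{16s}-1}4\le5s .
\]
For the replacement, $I(m)\ge\tanh^2(3\sqrt s)\ge5s$. This proves the claim.

Making the replacement at each vertex gives $\cR_Y\ge\cR(9s)$, where $\cR(t)$
refers to one observation of amplitude $\sqrt t$ at every vertex.
For this family $\Gamma_v=1$ and $e^{4h_*}\le4$.
The first property is now Lemma~\ref{lem:rate}. The second follows from
\eqref{eq:rate}, \eqref{eq:transport} and $\cR(t)\le H$.
Finally, $d(1-\tanh^2x)\ge\Delta/3$ on $[0,\beta]$ when $\varepsilon\le1/64$.
\end{proof}

\begin{corollary}\label{cor:crude}
If $\delta>0$, then $\KAT\le e^{216/\delta}$.
\end{corollary}
\begin{proof}
Since $\Delta\beta_c\le2$, applying Lemma~\ref{lem:reduce} with $s=1/100$
two hundred times removes all couplings. By \eqref{eq:subcritical} we may take
$\Lambda=3/\delta$ each time. Product measures have $\KAT=1$, so
\eqref{eq:compose} gives the bound.
\end{proof}

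\section{Damping by sparse fields}\label{sec:damping}

In this section $G$ is $\Delta$-regular and $|J_e|\le\beta_c$; zero couplings
are allowed. The kernel $B$ is then stochastic. Let
$\widetilde B(e,e')=B(e,e')\sgn J_{e'}$.
A \emph{continuation of $e$ of length $j$} is a sequence
$e\to e_1\to\dots\to e_j$, and its endpoint is the head of its last edge.
Call $e$ \emph{$R$-regular} if its continuations with lengths in
$[R,2R-1]$ all have different endpoints. Every edge is $1$-regular.
Let $\irr$ be the indicator of the directed edges that are not $R$-regular.

Fix a root $u$ and a field $y$. On the non-root nodes of the tree define
\[
 \xi_\nu=\tanh x_\nu,\qquad(PF)(\nu)=\sum_cp_cF(c),\qquad
 (|P|F)(\nu)=\sum_c|p_c|F(c),\qquad\ell=1-|P|1 .
\]
Of the $d$ edges that can follow $\nu\ne o$ without backtracking, let $k_\nu$
lead back onto $\nu$. The others correspond to children. By \eqref{eq:slope},
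\begin{equation}\label{eq:loss}
 \ell_\nu=\theta k_\nu+\sum_c(\theta-|p_c|),\qquad
 \theta-|p_c|\ge(1-\theta^2)\theta\xi_c^2 .
\end{equation}
In particular $\ell\ge0$. Since $\omega_c=\omega_\nu|p_c|$, the operators $P$
and $|P|$ are contractions for the seminorms $\av{|F|}$ and
$\av{F^2}^{1/2}$. For a function $F$ of directed edges, \eqref{eq:loss} also
gives
\begin{equation}\label{eq:compare}
 |\widetilde BF-PF|\le\ell\,\|F\|_\infty,\qquad
 0\le BF-|P|F\le\ell\,\|F\|_\infty\quad\text{if }F\ge0 .
\end{equation}

\begin{lemma}\label{lem:sums}
We have $\av\ell\le2$ and $\av{\xi^2}\le1/(1-\theta)$.
For $F\ge0$ on directed edges and $j\ge0$,
\begin{equation}\label{eq:invariance}
 |\av{B^jF}-\av F|\le2j\|F\|_\infty .
\end{equation}
Moreover $\av\irr\le8Rd^{4R}$.
\end{lemma}
\begin{proof}
The difference $\av F-\av{|P|F}$ is the sum of $\omega_cF(c)$ over the children
of the root. Their weights total at most $\Delta\theta=1+\theta$.
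Taking $F=1$ bounds $\av\ell$. With \eqref{eq:compare} we get
\eqref{eq:invariance} for $j=1$, and hence for all $j$.
Summing the second part of \eqref{eq:loss} over all nodes, the root included,
\[
 (1-\theta^2)\av{\xi^2}\le\sum_\nu\omega_\nu\sum_c(\theta-|p_c|)
 \le\av\ell+\sum_{c\text{ child of }o}(\theta-\omega_c)=1+\theta .
\]

Suppose that $e$ is not $R$-regular, so two continuations shorter than $2R$
have the same endpoint. Then some continuation of length $4R$ repeats a
vertex. This is clear if one of the two does. Otherwise, follow the first
past the vertex where they separate until it next meets the second,
and return to that vertex along the second.
A node with last edge $e$ therefore has at most $d^{4R}-1$ descendants $4R$
levels below it, and $1-|P|^{4R}1\ge\theta^{4R}$ at this node.
On the other hand, $\av{1-|P|^{4R}1}=\sum_{j<4R}\av{|P|^j\ell}\le8R$.
\end{proof}

The cavity fields $\xi_\nu$ depend on the whole path $\nu$.
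We transfer the bound on $\av{\xi^2}$ to a linear function of the external
field that lives on $G$, keeping the leading constant.
Let $\bar a$ be the field $a$ truncated coordinatewise to $[-3,3]$.

\begin{lemma}\label{lem:filter}
Let $y=a+b$ with $\|b\|_\infty\le1$. Let $0<\eta\le1/2$, $r=1-\eta$, and
$X=(I-r\widetilde B)^{-1}(\bar a+b)$. For every $W>0$,
\[
 \av{\min(|X|,W)^2}\le\frac1{r(1-\theta)}+CW\eta^{-2}.
\]
\end{lemma}
\begin{proof}
We first check that, at every non-root node,
\begin{equation}\label{eq:linear}
 |(I-P)\xi-(\bar a+b)|\le C(\xi^2+\ell).
\end{equation}
The left side is at most $6$, so we may assume $|\xi_\nu|\le1/2$.
Then \eqref{eq:tree} gives $|y_{v(\nu)}|\le|x_\nu|+d\beta_c\le2$, so the truncation has
no effect at $v(\nu)$. The expression to be bounded is thus
\[
 (\xi_\nu-x_\nu)+\zeta_\nu+\sum_c\big(f_{J_c}(x_c)-p_c\xi_c\big).
\]
Recall that $|\arctanh w-w|\le w^2$ for $|w|\le1/2$. This gives
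$|\xi_\nu-x_\nu|\le\xi_\nu^2$ and
$|f_{J_c}(x_c)-p_c\xi_c|\le\theta\xi_c^2+(\theta-|p_c|)$.
Also $|\zeta_\nu|\le\beta_ck_\nu\le2\theta k_\nu$.
Now \eqref{eq:linear} follows from \eqref{eq:loss}.

Since $\|X\|_\infty\le4/\eta$, \eqref{eq:compare} shows that $(I-rP)X$ differs
from $\bar a+b$ by at most $4\ell/\eta$.
By \eqref{eq:linear} and Lemma~\ref{lem:sums},
\[
 (I-rP)X=(I-P)\xi+\mathrm{err},\qquad\av{|\mathrm{err}|}\le C/\eta .
\]
Put $z=(I-rP)^{-1}\xi$. Then $X=(I-P)z+X'$, where $\av{|X'|}\le C\eta^{-2}$.
Expanding the squares,
\[
 \av{\xi^2}-r\av{(z-Pz)^2}
 =\av{(z-rPz)^2}-r\av{(z-Pz)^2}
 =(1-r)\big(\av{z^2}-r\av{(Pz)^2}\big)\ge0 .
\]
The function $\min(|x|,W)^2$ is $2W$-Lipschitz, so
$\av{\min(|X|,W)^2}\le r^{-1}\av{\xi^2}+2W\av{|X'|}$.
\end{proof}

We now choose the vertices to be observed. Let $\eta_0$ be a sufficiently small
absolute constant; the constants $C$ in this section do not depend on it.
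For $g\ge0$ put
\[
 \eta_g=\eta_0^{2^g},\qquad t_g=\eta_g^{200},\qquad\rho_g=\eta_g^4,\qquad
 h_g(t)=\sqrt{(\min(t,t_g)-t_{g+1})_+/\rho_g}.
\]
The amplitude $h_g$ grows only during $[t_{g+1},t_g]$, and never exceeds
$\eta_g^{98}$. Given sets $S_0,\dots,S_M\subseteq V$, let $\cY(t)$ consist of the
fields $a+b_0+\dots+b_M$, where $b_g$ vanishes off $S_g$ and equals
$\pm h_g(t)$ on $S_g$, with an arbitrary sign at each vertex.

\begin{proposition}\label{prop:damping}
For every field $a$ and every $M\ge1$ there are sets $S_0,\dots,S_M$ with the
following properties, for every root $u$.
\begin{enumerate}
\item For $g\le M$ and every field $y$,
\[
 \rho_g^{-1}\sum_{v\in S_g}|\Psi_y(u,v)|\le(1+\eta_g)\chi_u(y)+\eta_g^{-190}.
\]
\item If $g<M$, $t\in[t_{g+1},t_g]$, and $y$ is within $\ell^\infty$ distance
$\eta_g^3\sqrt t$ of $\cY(t)$, then
\[
 \chi_u(y)\le(1+C\eta_g)/t .
\]
\end{enumerate}
\end{proposition}
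\begin{proof}
Put $R_g=\lceil23\log_d(1/\eta_g)\rceil$ and $N_g=d^{R_g}\ge\eta_g^{-23}$.
When $g$ is fixed we omit it from $\eta,\rho,R,N$, and write $r=1-\eta$.
We have $8R\le1/\eta$.
If $R\ge2$, then $N\le d^{2(R-1)}\le\eta^{-46}$. If $R=1$, every edge is
regular. In both cases Lemma~\ref{lem:sums} gives
\begin{equation}\label{eq:irregular}
 \av\irr\le\eta^{-185}.
\end{equation}

\emph{A local statistic.}
Place each vertex in each $S_g$ independently, with probability $\rho_g$.
Fix $g<M$ and $t\in[t_{g+1},t_g]$. Write $h=h_g(t)$, $h'=h_{g+1}(t)$,
$\rho'=\rho_{g+1}=\eta^8$ and $W=\eta^{-5}\sqrt t$. Then
\begin{equation}\label{eq:amplitudes}
 (1-\eta)t\le\rho h^2+\rho'h'^2\le t,\qquad
 \rho h+\rho'h'\le2\eta^2\sqrt t,\qquad R(h+h')\le W/2 .
\end{equation}
Let $\alpha=(I-r\widetilde B)^{-1}\bar a$, which is deterministic, and set
\[
 \Xi_t(e)=\min_{b=b_g+b_{g+1}}
 \min\Big(\Big|\alpha(e)+\sum_{j<R}\big((r\widetilde B)^jb\big)(e)\Big|,\,W\Big)^2 ,
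\]
where the outer minimum is over all choices of signs.

Let $e_0$ be $R$-regular, and let $e$ be the last edge of one of its $N$
continuations of length $R$. The continuations of $e$ shorter than $R$ have
distinct endpoints. So the sum over $j$ has the form $\sum_i\pm Z_i$ with
independent $Z_i\ge0$. Each of the $d^j$ endpoints $w$ at length $j$ contributes
the two variables $(r\theta)^jh\one_{S_g}(w)$ and $(r\theta)^jh'\one_{S_{g+1}}(w)$.
With $Z=\sum_iZ_i$, \eqref{eq:amplitudes} and $\theta^R\le\eta$ give
\[
 Z\le\frac W2,\qquad\E Z\le\eta\sqrt t,\qquad
 \sum_i\E Z_i^2=(\rho h^2+\rho'h'^2)\sum_{j<R}(r^2\theta)^j
 \ge\frac{(1-C\eta)t}{1-\theta}.
\]
If $|\alpha(e)|\le3\sqrt t$, the cutoff $W$ is not exceeded, and
\[
 \Xi_t(e)\ge\sum_iZ_i^2-\sum_{i\ne j}Z_iZ_j-6\sqrt t\,Z .
\]
If $|\alpha(e)|>3\sqrt t$, then $\Xi_t(e)\ge(3\sqrt t-Z)_+^2\ge9t-6\sqrt t\,Z$.
In either case $\E\,\Xi_t(e)\ge(1-C\eta)t/(1-\theta)$.

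\emph{Choice of the sets.}
Let $\mathcal T_g=[t_{g+1},t_g]\cap(t_{g+1}+\eta^{410}\mathbb Z)$.
For each $g\le M$ and each $R_g$-regular $e_0$ we ask that
\begin{align}
 B^R\one_{S_i}(e_0)&\le(1+\eta)\rho_i
   &&\text{for }i\in\{g,g+1\},\ i\le M,\label{eq:density}\\
 B^R\Xi_t(e_0)&\ge(1-C\eta)t/(1-\theta)
   &&\text{for }t\in\mathcal T_g,\text{ if }g<M.\label{eq:energy}
\end{align}
By regularity, each left side is the average of $N$ independent variables.
They lie in $[0,1]$ in \eqref{eq:density}, where the permitted deviation from
the mean is at least $\eta^9$. They lie in $[0,W^2]$ in \eqref{eq:energy}, where,
after increasing $C$, it is at least $\eta t=\eta^{11}W^2$.
Let $\mathcal B_{g,e_0}$ be the event that one of these requirements fails.
Hoeffding's inequality and $N\eta^{22}\ge N^{1/23}\ge1/\eta$ give
\[
 \Pr(\mathcal B_{g,e_0})\le\eta^{-211}\exp(-2N\eta^{22})\le\exp(-N_g^{1/23}).
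\]
This event depends only on $S_g$ and $S_{g+1}$ within distance $2R_g$ of the head
of $e_0$. Since $R_{g+1}\le2R_g$, it can share variables with
$\mathcal B_{g',e'}$ only if $|g-g'|\le1$ and the two heads are within distance
$6R_g$. There are at most $18N_g^7$ such events, itself included, and each has probability at
most $\exp(-N_g^{1/46})$. Their probabilities sum to at most $1/8$ when $\eta_0$
is small. The general Lov\'asz local lemma~\cite[Chapter~19]{MR}, with each event
given twice its probability as weight, shows that
\eqref{eq:density} and \eqref{eq:energy} can all hold together. Fix such sets.

\emph{The first property.}
By \eqref{eq:paths}, \eqref{eq:invariance}, \eqref{eq:density} and
\eqref{eq:irregular},
\[
 \sum_{v\in S_g}|\Psi_y(u,v)|\le1+2R+\av{B^R\one_{S_g}}
 \le1+2R+(1+\eta)\rho\chi+\eta^{-185}.
\]
Divide by $\rho=\eta^4$.

\emph{The second property.}
Recall that $\eta^{400}\le t\le\eta^{200}$. Rounding $t$ down to
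$\mathcal T_g$ changes it by a relative amount at most $\eta^{10}$, and changes
$h_g(t)$ by at most $\eta^{203}$. The amplitudes $h_i(t)$ vanish for $i<g$, and
their sum over $i\ge g+2$ is at most $2\eta^{392}$. We may therefore assume that
\[
 t\in\mathcal T_g,\qquad y=a+b+b',\qquad b=b_g+b_{g+1},\qquad
 \|b'\|_\infty\le\eta^2\sqrt t .
\]
Let $X=(I-r\widetilde B)^{-1}(\bar a+b+b')$.
By \eqref{eq:density} and \eqref{eq:amplitudes},
$B^R|b|\le4\eta^2\sqrt t+W\irr$. Hence
\[
 \Big|X-\alpha-\sum_{j<R}(r\widetilde B)^jb\Big|\le5\eta\sqrt t+\varphi,
 \qquad\varphi=W\sum_{j\ge0}r^jB^j\irr .
\]
It follows that $\sqrt{\Xi_t}\le\min(|X|+\varphi,W)+5\eta\sqrt t$, and so
\[
 \Xi_t\le(1+\eta)\big(\min(|X|,W)^2+2W\varphi\big)+50\eta t .
\]
By \eqref{eq:invariance} and \eqref{eq:irregular},
$W\av\varphi\le2W^2\eta^{-186}\le2\eta^4$. Also $W\eta^{-2}\le\eta$.
Lemma~\ref{lem:filter} now gives
\[
 \av{\Xi_t}\le\frac{1+C\eta}{1-\theta}+50\eta t\chi .
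\]
In the other direction, \eqref{eq:invariance}, \eqref{eq:energy} and
\eqref{eq:irregular} give
\[
 \av{\Xi_t}\ge\av{B^R\Xi_t}-2RW^2
 \ge\frac{(1-C\eta)t}{1-\theta}(\chi-\eta^{-185})-2RW^2 .
\]
Both $t\eta^{-185}$ and $2RW^2$ are at most $\eta$. The two bounds have the same
factor $1/(1-\theta)$, and comparing them yields $t\chi\le1+C\eta$.
\end{proof}

\section{Entropy tensorization}\label{sec:AT}

We prove Theorem~\ref{thm:AT}. The constant $\eta_0$ is now fixed, so $t_0$ is an
absolute constant. By Corollary~\ref{cor:crude} we may assume $0<\delta<t_0$ in the
first assertion.
We may also assume that $G$ is $\Delta$-regular.
Indeed, taking two copies of a graph, joining each vertex of degree less than
$\Delta$ to its twin, and repeating, embeds $G$ in a finite simple
$\Delta$-regular graph. Give zero couplings and fields to all edges and
vertices outside the original $G$. This only adds independent spins,
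which cannot decrease $\KAT$.

Let $M\ge1$ be least with $t_M\le\delta$, and take the sets from
Proposition~\ref{prop:damping}. For each $g\le M$ and each $v\in S_g$, make a
binary observation of $v$ with amplitude $h_g(t)$.
The posterior fields at time $t$ lie in $\cY(t)$, and $\cR(t_{M+1})=H$.
For $t\in(t_{g+1},t_g)$ we have $\Gamma=\one_{S_g}/\rho_g$ and $h_*\le\eta_g$.
Lemma~\ref{lem:rate} applies with
\[
 \Lambda(t)=\frac3\delta+\eta_g^{-190}\quad(t\le\delta),\qquad
 \Lambda(t)=\frac{1+C\eta_g}t\quad(t>\delta).
\]
The first case uses \eqref{eq:subcritical} and the first property in
Proposition~\ref{prop:damping}. The second uses both properties. There $g<M$,
$\eta_g^{-190}\le\eta_g/t$, and the perturbations to be considered have size at most
$2t/\rho_g\le\eta_g^3\sqrt t$. Integrating, for $H>0$,
\begin{equation}\label{eq:sharp}
 \log\frac H{\cR(t_0)}
 \le C+\log\frac{t_0}\delta+C\sum_{g\ge0}\eta_g\log\frac1{\eta_g}
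 \le C+\log\frac1\delta .
\end{equation}

It remains to bound $\KAT$ for a posterior $\mu_y$ with $y\in\cY(t_0)$.
By Proposition~\ref{prop:damping} and \eqref{eq:paths},
$\|\Psi_{y'}\|_\infty\le3/t_0$ whenever
$\|y'-y\|_\infty\le\eta_0^3\sqrt{t_0}$.
So the first part of Lemma~\ref{lem:reduce} applies to $\mu_y$ with $s=t_0^2$ and
$\Lambda=3/t_0$. It retains a constant fraction of the entropy, and its
posteriors have slack at least $t_0^2/3$.
Corollary~\ref{cor:crude} and \eqref{eq:compose} show that $\mu_y$ has
$\KAT\le C$. A further use of \eqref{eq:compose}, with \eqref{eq:sharp},
gives $H\le(C/\delta)\,\cE(\pi\|\mu)$.

For the second assertion, return to the original graph and put
$\lambda=\max(\varepsilon,n^{-1/2})$.
Apply Lemma~\ref{lem:reduce} six hundred times with $s=\lambda/100$.
By Theorem~\ref{thm:influence} we may take $\Lambda=C(\sqrt n+n\varepsilon)$ each time,
so that $s\Lambda\le C(1+n\varepsilon^2)$.
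The final slack is at least $\lambda$. The first assertion and \eqref{eq:compose} give
$\KAT\le C\lambda^{-1}e^{C(1+n\varepsilon^2)}$, which completes the proof.

To see that $1/\delta$ is the correct order, take $J_e=\beta$ and zero field on a
$\Delta$-regular graph of girth greater than $2j$.
Griffiths' inequalities give
$\E\sigma_u\sigma_v\ge(\tanh\beta)^{\operatorname{dist}(u,v)}$, and hence
$\Var\sum_v\sigma_v\ge n\sum_{i\le j}(1-\delta)^i$.
Linearizing the definition of $\KAT$ at $\pi=\mu$ bounds the same variance by
$n\KAT$. Letting $j\to\infty$, the supremum of $\KAT$ over graphs is at least
$1/\delta$.

\section{Glauber dynamics}

Theorem~\ref{thm:AT} alone would leave a logarithm in the mixing time, as well
as a dependence on the fields. The logarithm disappears because large entropy
decays faster than small entropy.

\begin{proposition}\label{prop:large}
There is an absolute constant $C_2$ such that, if $\varepsilon\le1/64$ and
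$H=D(\pi\|\mu_a)$ satisfies $C_2n\varepsilon^2\le H\le6n$, then
\[
 H^{3/2}\le C\sqrt n\,\cE(\pi\|\mu_a).
\]
\end{proposition}
\begin{proof}
Assume $H>0$. Put $\lambda=\sqrt{H/n}$ and $s=c_1\lambda$, with $c_1$ a small absolute
constant. Then $s\le1/100$, and the choice $C_2=(6/c_1)^2$ ensures
$\varepsilon\le s/6\le\lambda$.
The second part of Lemma~\ref{lem:reduce} gives $H-\cR_Y\le2Cc_1H\le H/2$.
The posteriors have slack at least $s/6$. By Theorem~\ref{thm:AT} and
\eqref{eq:compose}, $H/2\le(C/s)\,\cE(\pi\|\mu_a)$.
\end{proof}

We now prove Theorem~\ref{thm:mixing}. In both of its cases $\Delta\beta\le2$.
Let $\mu^0$ be the product measure with fields $a$. Then $\mu^0\le e^{2n}\mu_a$,
and an update at $v$ produces each value with probability at most $e^4$ times
its probability under $\mu^0$, whatever the other spins are.
After $\lceil n\log(8n)\rceil$ steps, every vertex has been updated with
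probability at least $7/8$. Condition on any sequence of updated vertices for
which this happens, and consider the last update at each vertex.
The resulting law is at most $e^{4n}\mu^0\le e^{6n}\mu_a$.
Its relative entropy is thus at most $6n$, for every initial state and every field.

Let $\pi_k$ be the law $k$ steps later, and put $H_k=D(\pi_k\|\mu_a)$.
Convexity and the chain rule give
\[
 H_{k+1}\le H_k-\cE(\pi_k\|\mu_a)/n .
\]
Fix $H_*\ge\max(1,C_2n\varepsilon^2)$. While $H_k>H_*$,
Proposition~\ref{prop:large} gives $H_{k+1}\le H_k-c(H_k/n)^{3/2}$, and hence
$H_{k+1}^{-1/2}\ge H_k^{-1/2}+cn^{-3/2}$.
The entropy is therefore at most $H_*$ after $1+Cn^{3/2}H_*^{-1/2}$ steps.
After another $\lceil n\KAT\log(32H_*)\rceil$ steps it is at most $1/32$, and by
Pinsker's inequality the total variation distance is at most $1/8$.
Adding the probability of the discarded update sequences, we obtain
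\[
 \Tmix\le C\big(n\log(8n)+n^{3/2}H_*^{-1/2}+n\KAT\log(2H_*)\big).
\]
For the first bound in Theorem~\ref{thm:mixing}, take $H_*=1+C_2n\varepsilon^2$ and use
Theorem~\ref{thm:AT}. For the second, take $H_*=n\delta^2$, use $\KAT\le C/\delta$, and
note that $\log n\le\log(n\delta^2)+2/\delta$.

\end{document}
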